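\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}

\def\cX{{\cal X}}
\def\cZ{{\cal Z}}
\def\cP{{\cal P}}
\def\cD{{\cal D}}
\def\cH{{\cal H}}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\reals{{\mathbb R}}
\def\eps{\varepsilon}
\def\beps{\bar\varepsilon}
\def\tv{d_{\rm TV}}

\begin{document}

\title{Noisy Sums Are Universal for Differential Privacy\\ without an Honest Majority}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Parties connected by private channels can run any differentially private algorithm on their joint data, with no trusted curator and no computational assumption, if most of them are honest. Without an honest majority they can still add up their data and perturb the sum. We show that for statistical problems they can do essentially nothing else. Take any protocol with $n$ clients and two servers, with any number of rounds, that is private against either server colluding with the other clients. On any family of $N$ data distributions, its output can be reproduced from $O(\log N)$ sums with Gaussian noise, each over $\tilde O(n)$ fresh clients. It can also be reproduced, on all distributions at once, from polynomially many statistical queries. The same holds for protocols without servers that tolerate $51\%$ collusion, on every task that survives dilution of the data, and we show that this restriction cannot be dropped. Consequently, private PAC learning without an honest majority is equivalent to statistical query learning, and selecting one of $N$ attributes takes $\tilde\Theta(\sqrt N)$ users, however many rounds of shuffling or secure aggregation are used. Such lower bounds were known only under restricted interaction. The proofs rest on a new hybrid inequality in which every hybrid is compared with the same reference experiment.
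\end{abstract}

\section{Introduction}
\label{sec:int}

A differentially private algorithm is usually described as if one trusted curator held all the data. When the data stay with their owners, the algorithm becomes a protocol, and privacy must hold against participants who pool what they have seen. We consider parties who follow the protocol, communicate over private pairwise channels and a broadcast channel, and have unlimited computing power. The \emph{view} $V_C(x)$ of a coalition $C$ on inputs $x$ consists of the inputs and coins of its members and all messages they receive.

\begin{definition}[Privacy against a coalition, cf.\ \cite{DMNS06,DKM06,BNO08}]
A protocol is \emph{$(\eps,\delta)$-private against $C$} for a party $i\notin C$ if, for all inputs $x,x'$ that differ only at party $i$ and all sets $S$,
\[
\prob(V_C(x)\in S)\;\le\; e^{\eps}\,\prob(V_C(x')\in S)+\delta\;.
\]
It \emph{tolerates $t$ colluders} if this holds for all $C$ with $|C|\le t$ and all $i\notin C$.
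\end{definition}

The basic question is what can be computed for a given amount of collusion. Both ends of the range are understood. If fewer than half of the parties collude, secure computation replaces the curator at no cost in accuracy \cite{BGW88}. If all parties but one may collude, we are in the local model. There Kairouz, Oh and Viswanath \cite{KOV17} proved that, for one-bit inputs and $\delta=0$, every interactive protocol can be simulated from randomized response, which is therefore optimal for every function and every measure of accuracy. For larger inputs, the local model is polynomially equivalent to the statistical query model \cite{KLNRS11,Kea98}.

Between the two ends lies the range in which half of the parties may collude, but some server or some users remain honest. This is the trust assumption of two-server aggregation \cite{CB17,Ste20}, and of secure aggregation \cite{Bon17} and shuffling \cite{CSUZZ19} when they must resist a colluding majority. General secure computation is impossible here \cite{CK91}. Sums can still be computed securely, so the Gaussian mechanism is available with the noise level of the central model, and the composition theorem allows it to be used repeatedly. It was not known whether anything more is available. Cheu and Ullman \cite{CU21}, following \cite{BCJM21}, proved strong lower bounds for shuffle protocols in which each user speaks once. Cheu and Yan \cite{CY23} proved such bounds for non-interactive multi-server protocols. These results leave open that interaction restores the power of the curator, as it does for shuffling with an honest majority \cite{BHNS20}. The two-party lower bounds of \cite{MMPRTV10} allow interaction, but they do not apply to i.i.d.\ data, since either party can then work with its own sample.

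Our main result is that interaction does not restore this power, and that the Gaussian mechanism is universal in this range. Every two-server protocol on $n$ i.i.d.\ samples can be simulated by noisy sums, with a factor of about $\log N$ more samples when there are $N$ candidate distributions (Theorem~\ref{thm:gauss}). The simulation is in total variation, so it preserves every bounded measure of accuracy at once. A second simulation uses statistical queries and needs no assumption on the distribution (Theorem~\ref{thm:sq}). Both extend to protocols without servers that tolerate any constant fraction of colluders above one half, provided the data may be diluted (Theorem~\ref{thm:threshold}). None of the bounds depends on the number of rounds or on the amount of communication.

As in \cite{KOV17}, we read privacy as a limit on hypothesis testing. Two ideas turn this reading into a simulation.
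\begin{itemize}
\item The first is an \emph{anchored} hybrid inequality (Theorem~\ref{thm:hybrid}). The effect of changing the distribution of all clients is at most the sum of the effects of changing one client, each measured \emph{from the same starting point}. The usual hybrid argument measures the effect of client $i$ after the earlier clients have changed, and by then the protocol may have learned which question to ask. We prove the inequality by changing each client through one server and changing it back through the other.

\item The second is a fixed point argument. The inequality shows that, near a reference distribution $Q$, the protocol is no more sensitive than one linear query $F_Q$. We choose $Q$ to be central among the candidate distributions, as measured by its own query $F_Q$. Then either $Q$ can stand in for the true distribution, or a noisy sum of $F_Q$ gives evidence against half of the candidates.
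\end{itemize}

The inequality is related to the cut-and-paste and Pythagorean lemmas of communication complexity \cite{BJKS04} and to their multi-party forms \cite{Jay09,BGMNW16}, which underlie lower bounds for interactive local privacy \cite{DR19}. Those results need the inputs to be independent given a transcript that is itself private. With private channels and secret sharing there need be no such transcript.

Section~\ref{sec:test} presents the inequality and Section~\ref{sec:univ} the simulations. Section~\ref{sec:apps} gives nearly tight bounds for selection, characterizes PAC learning, and treats interactive shuffling. Section~\ref{sec:dilution} shows that dilution is needed when there are no servers. The remaining sections contain the proofs.

\section{Collusion as Hypothesis Testing}
\label{sec:test}

Each data point lies in a finite set $\cX$. A protocol has a finite schedule and finite message alphabets, all arbitrarily large, and its output is a function of the broadcast messages. We write $\tv$ for total variation distance, $f(P)=\E_{x\sim P}f(x)$, and $\beps=e^\eps-1$, where $\eps>0$.

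\begin{definition}
\label{def:two}
A \emph{two-server protocol} has clients $1,\dots,n$ and two further disjoint groups of parties, $L$ and $R$, called the servers. Members of $L$ and $R$ have no inputs, or independent inputs with fixed known distributions. The protocol is \emph{$(\eps,\delta)$-private} if, for every client $i$, it is $(\eps,\delta)$-private for $i$ against both $L\cup([n]\setminus\{i\})$ and $R\cup([n]\setminus\{i\})$.
\end{definition}

Any party may talk to any other at any time. The definition covers every system of $s\ge2$ servers in which $\lceil s/2\rceil$ of them may collude with the clients: split the servers into two groups. We write $\Pi(P)$ for the law of the output of a protocol $\Pi$ when the clients hold i.i.d.\ samples from $P$.

Let $\ell_i$ be the list of messages exchanged privately between client $i$ and $L$, and let $r_i$ be the same for $R$. Let $w$ consist of the broadcast messages, the messages between two clients, and the messages between $L$ and $R$. The two coalitions in Definition~\ref{def:two} see, respectively,
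\[
V_i^L=(w,\ell,r_{-i})\qquad\text{and}\qquad V_i^R=(w,\ell_{-i},r)\;,
\]
where $\ell=(\ell_1,\dots,\ell_n)$, $r=(r_1,\dots,r_n)$, and the subscript $-i$ omits entry $i$.

Fix distributions $P$ and $Q$ on $\cX$, and consider the following hypotheses about the independent inputs of the clients:
\begin{align*}
H_\emptyset&:\ \text{every client's input has law }Q\;,\\
H_{i}&:\ \text{client $i$'s input has law $P$, and the others have law }Q\;,\\
H_{[n]}&:\ \text{every client's input has law }P\;.
\end{align*}
Let $a_i$ be the total variation distance between the laws of $V_i^L$ under $H_\emptyset$ and under $H_i$. Thus $1-a_i$ is the least possible sum of the false alarm and missed detection probabilities in this test. Define $b_i$ in the same way from $V_i^R$.

\begin{thm}[Anchored hybrid inequality]
\label{thm:hybrid}
For every two-server protocol $\Pi$, private or not, and all $P$ and $Q$,
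\[
\tv\big(\Pi(P),\Pi(Q)\big)\;\le\;\sum_{i=1}^n (a_i+b_i)\;.
\]
\end{thm}

The proof is in Section~\ref{sec:proofhybrid}. Both kinds of terms are needed. Suppose the clients hand their data to $L$, who privately selects the most biased of $N$ attributes. Let $Q$ be unbiased and let $P$ bias one random attribute. Then each $b_i$ is $O(\beps/\sqrt N)$ on average, yet $O(\log N)$ clients make the left side close to one for constant $\eps$.

Privacy says that each $a_i$ and $b_i$ is controlled by bounded test functions. Since all these terms are anchored at $Q$, the functions do not depend on $P$.

\begin{coro}[Linearization]
\label{coro:linear}
Let $\Pi$ be an $(\eps,\delta)$-private two-server protocol with at most $n$ clients. For every $Q$ there is a finitely supported distribution $\cD_Q$ on functions $f:\cX\to[-1,1]$ such that, for every $P$,
\begin{equation}
\tv\big(\Pi(P),\Pi(Q)\big)\;\le\; n\beps\;\E_{f\sim\cD_Q}|f(P)-f(Q)|+4n\delta\;.
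\label{eq:linear}
\end{equation}
There are also maps $F_Q:\cX\to\reals^{\cX}$, continuous in $Q$ and with $\|F_Q(x)\|_2\le1$, such that
\begin{equation}
\tv\big(\Pi(P),\Pi(Q)\big)\;\le\; n\beps\,\|F_Q(P)-F_Q(Q)\|_2+4n\delta\;.
\label{eq:vector}
\end{equation}
\end{coro}

The proof is in Section~\ref{sec:prooflinear}. A term of order $n\delta$ is unavoidable, since each client may publish its input with probability $\delta$.

\section{Universality of Noisy Sums}
\label{sec:univ}

We first recall why there is no such theorem below one half.

\begin{thm}[\cite{BGW88}]
\label{thm:bgw}
Let $t<k/2$. Every function of the inputs of $k$ parties and of finitely many random bits can be computed so that the view of any $t$ parties can be sampled from their inputs and the output.
\end{thm}

With an honest majority, of users or of servers, every algorithm of the central model is therefore available. The following primitive needs no such assumption.

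\begin{definition}
A \emph{noisy sum} with batch size $M$ and noise $\sigma$ takes a query $F:\cX\to\reals^D$ with $\|F(x)\|_2\le 1$ for all $x$, and returns
\[
Y\;=\;\sum_{j=1}^M F(x_j)+{\cal N}(0,\sigma^2 I)\;,
\]
where $x_1,\dots,x_M$ are the inputs of $M$ clients that have not been used before.
\end{definition}

To implement it, each client splits $F(x_j)$ into two random additive shares, one for each server. Each server broadcasts the sum of its shares plus noise of variance $\sigma^2/2$ per coordinate. For $\eps\le1$ this is $(\eps,\delta)$-private with $\sigma=O(\sqrt{\log(1/\delta)}/\eps)$ \cite[Appendix A]{DR14}. A sequence of adaptively chosen noisy sums has the same guarantee, because each client takes part once. Without servers, the parties use a secure sum and each adds an equal share of the noise. If a fraction $h$ of them is honest, $\sigma$ grows by a factor of $1/\sqrt h$. We work over the reals; see \cite{KLS21} for discretization.

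\subsection{Simulation by the Gaussian mechanism}

A statistical task consists of a family of distributions and a loss that depends on the distribution and the output. The next theorem applies to all losses simultaneously.

\begin{thm}
\label{thm:gauss}
Let $\Pi$ be an $(\eps,\delta)$-private two-server protocol with at most $n$ clients. Let $\cP$ be a family of $N\ge2$ distributions on $\cX$, and let $\beta\in(0,1)$ and $\sigma\ge12$. There is an algorithm that accesses its data only through $T$ adaptively chosen noisy sums with noise $\sigma$ and batch size $M$, where
\[
T=\Big\lceil \frac{28800\,\ln N}{\beta}\Big\rceil\qquad\text{and}\qquad
M=\Big\lceil \frac{288\,n}{\beta^2}+\frac{24\,\sigma\beps\, n}{\beta}\Big\rceil\;,
\]
such that, for every $P\in\cP$, its output on i.i.d.\ samples from $P$ is within total variation distance $\beta+4n\delta$ of $\Pi(P)$.
\end{thm}

The proof is in Section~\ref{sec:proofgauss}. We have not optimized the constants. For $\eps\le1$, constant $\beta$ and any $\delta'\in(0,1/2)$, the simulation is an $(\eps,\delta')$-private two-server protocol with
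\[
O\big(n\,\log N\,\sqrt{\log(1/\delta')}\big)
\]
clients and $O(\log N)$ rounds, and each client contributes once. Up to this factor, noisy sums achieve the optimal sample complexity of every statistical task in the two-server model. An infinite family can be handled by passing to a fine enough net.

Some dependence on $N$ is necessary. Let $\cP$ consist of $N$ point masses. Two servers can identify the point from $O(\log(1/\delta)/\eps)$ clients, by adding truncated geometric noise to a secret-shared histogram. For noisy sums over $n'$ clients in total, any two hypotheses are at Kullback--Leibler divergence at most $2n'^2/\sigma^2$. Fano's inequality then gives $n'=\Omega(\sigma\sqrt{\log N})$.

\subsection{Simulation by statistical queries}

A \emph{statistical query} with tolerance $\tau$ specifies $f:\cX\to[-1,1]$ and receives an arbitrary number within $\tau$ of $f(P)$ \cite{Kea98}.

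\begin{thm}
\label{thm:sq}
Let $\Pi$ be an $(\eps,\delta)$-private two-server protocol with at most $n$ clients, let $\beta\in(0,1)$, and put $\eta=\min\{1,\beta/(2n\beps)\}$. There is an algorithm that makes ${\rm poly}(1/\eta,\,1/\beta,\,\log|\cX|)$ statistical queries with tolerance $\eta/8$ and whose output is within total variation distance $\beta+4n\delta$ of $\Pi(P)$, for every distribution $P$ on $\cX$.
\end{thm}

The proof is in Section~\ref{sec:proofsq}. Conversely, statistical queries can be answered by randomized response with polynomially many users \cite{KLNRS11}. So for $\delta\ll 1/n$, and up to polynomial factors in $n$ and $\log|\cX|$, two servers are no more useful than none. Every lower bound on the number and tolerance of statistical queries becomes an unconditional lower bound on the number of clients.

\subsection{Protocols without servers}

Now let all $k$ parties hold data, and let any $t\ge k/2$ of them collude. Fix a known distribution $P_0$ and a rate $\gamma\in(0,1]$. We write $\Pi_\gamma(P)$ for the law of the output when the inputs are i.i.d.\ from the \emph{diluted} distribution $\gamma P+(1-\gamma)P_0$.

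\begin{thm}
\label{thm:threshold}
Let $\Pi$ be a $k$-party $(\eps,\delta)$-private protocol that tolerates $t$ colluders, where $k/2\le t\le k-1$. Then Theorems~\ref{thm:gauss} and~\ref{thm:sq} hold for $\Pi_\gamma$ with $n=k$, with the error increased by
\[
\xi\;=\;\prob\big({\rm Bin}(k,\gamma)>2t+2-k\big)\;.
\]
If $t\ge(\frac12+c)k$ and $\gamma\le c$, then $\xi\le1/8$.
\end{thm}

The proof is in Section~\ref{sec:proofthreshold}. The error $\xi$ is exponentially small in $k$ whenever $\gamma$ is below $2t/k-1$ by a constant. For example, a protocol that tolerates $99\%$ collusion and $3\%$ contamination of its data can be replaced by noisy sums.

\section{Applications of the Simulation Theorems}
\label{sec:apps}

\subsection{Selection and counting queries}

Let $Q$ be a distribution on $\cX$, and let $\chi_1,\dots,\chi_N:\cX\to\{\pm1\}$ be orthonormal with mean zero under $Q$. For $\alpha\in(0,1]$ put $P_j=(1+\alpha\chi_j)Q$. The \emph{selection} problem is to output $j$ with probability at least $2/3$, given samples from $P_j$. When the $\chi_j$ are the coordinates of $\{\pm1\}^N$, this is the search for a biased attribute. When they are the parities of $d$ bits multiplied by a label, it is the problem of learning a noisy parity, with $N=2^d$.

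For $\eps\le1$, the exponential mechanism \cite{MT07} solves selection from $O(\log N/\alpha^2+\log N/(\alpha\eps))$ samples. By Theorem~\ref{thm:bgw}, so does a protocol with an honest majority. The bound $\Omega(\sqrt N/(\alpha\eps))$ was proved in \cite{CU21} for shuffle protocols in which each user speaks once. We obtain it for all protocols.

\begin{thm}
\label{thm:selection}
Let $N\ge10$. Suppose that an $(\eps,\delta)$-private protocol with $n$ users and $\delta\le1/(40n)$ solves selection. Suppose also that it is a two-server protocol, or that it tolerates $t\ge(\frac12+c)n$ colluders for some $c\ge\alpha$. Then
\[
n\;\ge\;\frac{\sqrt N}{3\alpha\beps}\;.
\]
For $\eps\le1$, one noisy sum solves selection with two servers and
\[
n\;=\;O\Big(\frac{\sqrt{N\log N\,\log(1/\delta)}}{\alpha\eps}+\frac{\log N}{\alpha^2}\Big)\;.
\]
The same bound holds without servers if a constant fraction of the users is honest.
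\end{thm}

The proof is in Section~\ref{sec:proofselection}. The term $\log N/\alpha^2$ is needed even without privacy, so the bounds match up to logarithmic factors. The sample complexity jumps from $\log N$ to $\sqrt N$ as the fraction of colluders crosses one half.

The theorem also bears on composition. Estimating all $N$ means $\chi_j(P)$ with error below $\alpha/2$ solves selection, and the $\chi_j$ can live on a domain of size $O(N)$. A curator can answer these queries with error growing polylogarithmically in $N$ \cite{HR10}. Without an honest majority, the $\sqrt N$ growth given by the composition theorem \cite{KOV17} cannot be improved by any protocol.

\subsection{PAC learning}

Distribution-free learning always survives dilution, since one can mix in copies of a single correctly labeled example. For parities, a lower bound for one-round shuffle protocols in this setting appears in \cite{NY22}.

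\begin{coro}
\label{coro:pac}
Let $\cH$ be a class of Boolean functions on a finite set $\cZ$, and let $\eps\le1$ and $\delta\le1/(100k)$. Suppose that a $k$-party $(\eps,\delta)$-private protocol tolerates $(\frac12+c)k$ colluders and, for every target in $\cH$ and every distribution, outputs a hypothesis of error at most $\alpha$ with probability $9/10$. Then $\cH$ can be learned to error $2\alpha/c$, with probability $2/3$, from ${\rm poly}(k,\log|\cZ|)$ statistical queries with tolerance $\Omega(\min\{1/k,\alpha/c\})$.
\end{coro}

\begin{proof}
Fix $z_0\in\cZ$. For each label $y_0$, apply the statistical query simulation of Theorem~\ref{thm:threshold} with $P_0$ the point mass at $(z_0,y_0)$, $\gamma=c$ and $\beta=1/20$. For the correct label the diluted distribution is realizable. With probability at least $0.9-0.05-0.04-0.125>2/3$, the simulation then returns a hypothesis of error at most $\alpha$ on the diluted distribution, and hence at most $\alpha/c$ on the original one. Choose between the two hypotheses using queries with tolerance $\alpha/(2c)$.
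\end{proof}

With the converse from \cite{KLNRS11}, a class can be learned by polynomially many users against $51\%$ collusion if and only if it can be learned from polynomially many statistical queries of inverse polynomial tolerance. Running time is not counted on either side. In particular, learning parities of $d$ bits to error $c/8$ takes $2^{\Omega(d)}$ users by \cite{Kea98}, even without label noise. Against $49\%$ collusion, $O(d)$ users suffice for constant $\alpha$ and $\eps$ \cite{KLNRS11,BGW88}.

\subsection{Interactive shuffling and secure aggregation}

\begin{coro}
\label{coro:shuffle}
Theorems~\ref{thm:threshold} and~\ref{thm:selection} and Corollary~\ref{coro:pac} remain true for protocols that may also call, any number of times, an ideal shuffler or an ideal summation over a finite abelian group, with public output.
\end{coro}

\begin{proof}
Replace each summation by the standard protocol. Every party sends one uniformly random additive share of its value to each party, and every party broadcasts the sum of the shares it holds. The view of any coalition can be sampled from its own values and the total, so privacy is unchanged. A shuffler outputs the histogram of the submitted messages, which is a sum modulo a large integer.
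\end{proof}

Beimel et al.\ \cite{BHNS20} showed that two rounds of shuffling compute every function if a majority is honest. Corollary~\ref{coro:shuffle} shows that if a majority may collude, no number of rounds gives efficient selection or parity learning.

\section{Tasks That Do Not Survive Dilution}
\label{sec:dilution}

Theorem~\ref{thm:gauss} needs no dilution, and one might expect the same of Theorem~\ref{thm:threshold}. This is false. For a line $\theta$ in the plane ${\mathbb F}_q^2$, let $P_\theta$ be the uniform distribution on $\theta$. The task is to output $\theta$ with probability at least $2/3$.

\begin{propo}
\label{prop:line}
Let $q\ge3$ be a prime power and $\eps,\delta,h\in(0,1/2)$.
\begin{itemize}
\item[(a)] An $(\eps,\delta)$-private two-server protocol with $n$ clients and $\delta\le1/(40n)$ that finds the line must have $n\ge\sqrt q/(3\beps)$.
\item[(b)] For an absolute constant $C$, if $k=\lceil C\log(q/\delta)/(\eps h^2)\rceil\le q$, then a $k$-party $(\eps,\delta)$-private protocol finds the line and tolerates $(1-h)k$ colluders.
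\end{itemize}
\end{propo}

The proof is in Appendix~\ref{sec:proofline}. Noisy sums are two-server protocols, so by (a) they cannot simulate the protocol in (b). That protocol lets the users veto wrong lines, and it relies on their unanimity, as does the common-element problem of \cite{BHNS20}.

Three questions remain open. We do not know whether $2t/k-1$ is the exact dilution rate at which noisy sums stop being universal. The best overhead in Theorem~\ref{thm:gauss} is only known to lie between about $\sqrt{\log N}$ and $\log N$, and our simulations are not computationally efficient. Finally, against computationally bounded coalitions, oblivious transfer restores the central model \cite{GMW87}. It is known to be necessary for some two-party tasks \cite{HMSTY25}, and we do not know whether it is necessary for beating noisy sums.

\section{Proof of Theorem \ref{thm:hybrid}}
\label{sec:proofhybrid}

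We define a random walk on transcripts that turns $H_\emptyset$ into $H_{[n]}$ one client at a time, altering only the messages exchanged with $L$. The walk may be killed, and the probability of this bounds the distance we want. To estimate it, we compare the walk with a shadow that undoes each step through $R$ and so never leaves $H_\emptyset$.

For $S\subseteq[n]$, let $\mu_S$ be the law of $(w,\ell,r)$ when the clients in $S$ have inputs from $P$ and the others from $Q$. The probability of a complete message history is a product with one factor per party. That factor depends only on the party's input and on the messages it sends and receives. Average over the independent inputs, and sum over the messages internal to $L$ and to $R$. This gives
\begin{equation}
\mu_S(w,\ell,r)\;=\;A(w,\ell)\,B(w,r)\prod_{i\in S}K_i'(w,\ell_i,r_i)\prod_{i\notin S}K_i(w,\ell_i,r_i)\;,
\label{eq:factor}
\end{equation}
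with nonnegative functions $A,B,K_i,K_i'$ that do not depend on $S$.

We use substochastic kernels, whose missing mass is the probability of being killed, and we write $|\nu|$ for the mass of a measure $\nu$. For such a kernel $U$, the loss $|\nu|-|\nu U|$ is the integral of a nonnegative function against $\nu$, so it is monotone in $\nu$. We set $0/0=0$.

\subsection{Changing one client and changing it back}

Define
\[
u_i=\sum_{\ell_i}A(w,\ell)K_i(w,\ell_i,r_i)\;,\qquad u_i'=\sum_{\ell_i}A(w,\ell)K_i'(w,\ell_i,r_i)\;.
\]
These are functions of $(w,\ell_{-i},r_i)$. The \emph{forward} kernel $U_i$ replaces $\ell_i$ by $\tilde\ell_i$ with probability
\[
\frac{A(w,\tilde\ell_i,\ell_{-i})\,K_i'(w,\tilde\ell_i,r_i)}{\max\{u_i,u_i'\}}\;.
\]
It changes only $\ell_i$, and it reads only $(w,\ell,r_i)$. By \eqref{eq:factor}, for $i\notin S$,
\begin{equation}
\mu_SU_i\;=\;\frac{u_i}{\max\{u_i,u_i'\}}\;\mu_{S\cup\{i\}}\;\le\;\mu_{S\cup\{i\}}\;.
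\label{eq:forward}
\end{equation}
The laws of $V_i^R=(w,\ell_{-i},r)$ under $\mu_\emptyset$ and $\mu_{\{i\}}$ are $u_iB\prod_{j\ne i}K_j$ and $u_i'B\prod_{j\ne i}K_j$. Hence
\begin{equation}
1-|\mu_\emptyset U_i|\;=\;\sum_{w,\ell_{-i},r}(u_i-u_i')_+\,B\prod_{j\ne i}K_j\;=\;b_i\;.
\label{eq:lossforward}
\end{equation}

Similarly, let $v_i=\sum_{r_i}BK_i$ and $v_i'=\sum_{r_i}BK_i'$, which are functions of $(w,\ell_i,r_{-i})$. The \emph{backward} kernel $W_i$ replaces $r_i$ by $\tilde r_i$ with probability
\[
\frac{B(w,\tilde r_i,r_{-i})\,K_i(w,\ell_i,\tilde r_i)}{\max\{v_i,v_i'\}}\;.
\]
It changes only $r_i$. The same computation gives
\begin{equation}
\mu_{\{i\}}W_i\;\le\;\mu_\emptyset\qquad\text{and}\qquad
1-|\mu_{\{i\}}W_i|\;=\;\sum_{w,\ell,r_{-i}}(v_i'-v_i)_+\,A\prod_{j\ne i}K_j\;=\;a_i\;.
\label{eq:backward}
\end{equation}

\subsection{The walk and its shadow}

Let $\rho_0=\zeta_0=\mu_\emptyset$, and define the walk and its shadow by
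\[
\rho_i=\rho_{i-1}U_i\qquad\text{and}\qquad \zeta_i=\zeta_{i-1}U_iW_i\;.
\]

\emph{The shadow is rarely killed.} If $\zeta_{i-1}\le\mu_\emptyset$, then $\zeta_{i-1}U_i\le\mu_{\{i\}}$ by \eqref{eq:forward}, and $\zeta_i\le\mu_\emptyset$ by \eqref{eq:backward}. So these inequalities hold for every $i$. By monotonicity of the loss, together with \eqref{eq:lossforward} and \eqref{eq:backward}, the shadow loses at most $b_i$ at $U_i$ and at most $a_i$ at $W_i$. Therefore
\[
|\zeta_n|\;\ge\;1-\sum_{i=1}^n(a_i+b_i)\;.
\]

\emph{The walk is killed no more often than its shadow.} We claim that the marginal of $\zeta_i$ on $(w,\ell,r_{i+1},\dots,r_n)$ is at most the corresponding marginal of $\rho_i$. This is clear for $i=0$. Assume it for $i-1$. The kernel $U_i$ reads and changes only coordinates among $(w,\ell,r_i,\dots,r_n)$. So the marginal of $\zeta_{i-1}U_i$ on those coordinates is at most that of $\rho_i$. The kernel $W_i$ can only change $r_i$ or remove mass. Summing out $r_i$ proves the claim for $i$. In particular, $|\rho_n|\ge|\zeta_n|$.

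\emph{The walk couples the two hypotheses.} By \eqref{eq:forward} and induction, $\rho_n\le\mu_{[n]}$. No $U_i$ changes $w$, so the $w$-marginal of $\rho_n$ is also at most that of $\mu_\emptyset$. The laws of $w$ under $H_\emptyset$ and $H_{[n]}$ thus have a common minorant of mass $|\rho_n|$. Their distance is at most $1-|\rho_n|\le\sum_i(a_i+b_i)$, and the output is a function of $w$. \qed

\section{Proof of Theorem \ref{thm:gauss}}
\label{sec:proofgauss}

Write $Y_P^F$ for the law of a noisy sum of $F$ over $M$ samples from $P$. All norms are Euclidean.

\subsection{What one noisy sum cannot distinguish}

Let $G_F(P)$ be the set of distributions $Q'$ for which some $\phi:\cX\to[-1,1]$ satisfies
\begin{equation}
\E_P\,\phi=0\;,\qquad \E_P\,\phi^2\le\frac{36}{M}\;,\qquad \big\|F(Q')-F\big((1+\phi)P\big)\big\|\le\frac{6\sigma}{M}\;.
\label{eq:G}
\end{equation}
So $Q'$ is reached from $P$ by one step hidden by the sampling error and one step hidden by the added noise. The constraints are jointly convex in $(Q',\phi)$, so $G_F(P)$ is convex.

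\begin{lemma}
\label{lem:close}
If $\tv(Y_P^F,Y_{P'}^F)\le1/30$, then $P'\in G_F(P)$.
\end{lemma}

\begin{proof}
Let $\Delta=F(P')-F(P)$, which we may assume is nonzero. Let $\Sigma$ be the covariance matrix of $F(x)$ under $P$, and put $g=(M\Sigma+\sigma^2I)^{-1}\Delta$. Under $P$, the variance of $\langle g,Y\rangle$ is
\[
s^2\;=\;M\,g^\top\Sigma g+\sigma^2\|g\|^2\;=\;\langle g,\Delta\rangle\;.
\]
Let $X=\langle g,Y-MF(P')\rangle$. Under $P'$, this is a sum of independent centered terms bounded by $2\|g\|$ and a Gaussian of variance $\sigma^2\|g\|^2\ge4\|g\|^2$. If $v$ is its variance, then $\E X^4\le3v^2+4\|g\|^2v\le4v^2$. The Cauchy--Schwarz and H\"older inequalities give
\[
\prob_{P'}(X\ge0)\;\ge\;\frac{(\E X_+)^2}{v}\;=\;\frac{(\E|X|)^2}{4v}\;\ge\;\frac{v^2}{4\,\E X^4}\;\ge\;\frac1{16}\;.
\]
Under $P$, the mean of $X$ is $-Ms^2$, so $\prob_P(X\ge0)\le1/(Ms)^2$ by Chebyshev's inequality. Since $1/16-1/36>1/30$, we must have $s\le6/M$.

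Take $\phi(x)=M\langle g,F(x)-F(P)\rangle$. It has mean zero under $P$, and
\[
|\phi|\le2M\|g\|\le\frac{2Ms}{\sigma}\le\frac{12}{\sigma}\le1\;,\qquad
\E_P\,\phi^2=M^2g^\top\Sigma g\le Ms^2\le\frac{36}{M}\;.
\]
Finally, $F((1+\phi)P)=F(P)+M\Sigma g$. The difference in \eqref{eq:G} therefore equals $\sigma^2g$, whose norm is at most $\sigma s\le6\sigma/M$.
\end{proof}

\begin{lemma}
\label{lem:standin}
If $Q\in G_{F_Q}(P)$, then $\tv(\Pi(P),\Pi(Q))\le\beta/2+4n\delta$.
\end{lemma}

\begin{proof}
Let $\tilde P=(1+\phi)P$ be as in \eqref{eq:G}. Its Kullback--Leibler divergence from $P$ is at most $\E_P\phi^2\le36/M$. By Pinsker's inequality,
\[
\tv(\Pi(P),\Pi(\tilde P))\;\le\;\sqrt{18n/M}\;\le\;\beta/4\;.
\]
By \eqref{eq:vector}, $\tv(\Pi(\tilde P),\Pi(Q))\le6\sigma\beps n/M+4n\delta\le\beta/4+4n\delta$.
\end{proof}

\subsection{A reference distribution that is central for its own query}

Given a probability vector $\pi$ on $\cP$, call $P\in\cP$ \emph{typical} for $F$ if
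\[
\pi\big\{P'\in\cP:\ \tv(Y_P^F,Y_{P'}^F)<1/60\big\}\;>\;1/2\;.
\]

\begin{lemma}
\label{lem:fixed}
For every $\pi$ there is a distribution $Q$ on $\cX$ such that $Q\in G_{F_Q}(P)$ for every $P$ that is typical for $F_Q$.
\end{lemma}

\begin{proof}
Let $\Phi(Q)$ be the intersection of the sets $G_{F_Q}(P)$ over all $P$ typical for $F_Q$, or the whole simplex if no $P$ is typical. This set is convex. Any two typical distributions have a common neighbor, so their noisy sums are within distance $1/30$. By Lemma~\ref{lem:close}, $\Phi(Q)$ contains every typical distribution. Hence it is never empty.

The graph of $\Phi$ is closed. Let $Q_m\to Q$ and $Q_m'\to Q'$ with $Q_m'\in\Phi(Q_m)$, and let $P$ be typical for $F_Q$. The law $Y_P^F$ is a finite mixture of Gaussians, so it is continuous in $F$ in total variation. The inequality defining a neighbor is strict, so $P$ is typical for $F_{Q_m}$ for all large $m$. The corresponding functions $\phi_m$ in \eqref{eq:G} have a limit point, which shows that $Q'\in G_{F_Q}(P)$.

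By Kakutani's theorem \cite{Kak41}, a map with closed graph from a simplex to its nonempty convex subsets has a fixed point $Q\in\Phi(Q)$.
\end{proof}

The map $\Phi$ depends on $\pi$ only through the collection of subsets of $\cP$ of weight above $1/2$. We fix one $Q$ for each of these finitely many collections.

\subsection{The simulator}

Let $\pi_1$ be uniform on $\cP$. In round $m=1,\dots,T$, the simulator takes the distribution $Q_m$ given by Lemma~\ref{lem:fixed} for $\pi_m$, and requests a noisy sum $Y_m$ of $F_{Q_m}$. Let $y_{m,P}$ be the density of this sum under $P$. The simulator updates
\[
\pi_{m+1}(P)\;\propto\;\pi_m(P)\sqrt{y_{m,P}(Y_m)}\;,
\]
using square roots of likelihoods as in \cite{WH01}. At the end it picks $m\in[T]$ uniformly, runs $\Pi$ internally on samples that it draws from $Q_m$, and returns the output.

Let $P^*\in\cP$ be the true distribution, and define
\[
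Z_m\;=\;\sum_{P\in\cP}\ \prod_{j<m}\sqrt{\frac{y_{j,P}(Y_j)}{y_{j,P^*}(Y_j)}}\;.
\]
Then $Z_1=N$, and $Z_m\ge1$ because of the term $P=P^*$. Given the past,
\[
\E\Big[\frac{Z_{m+1}}{Z_m}\Big]\;=\;\sum_{P}\pi_m(P)\int\sqrt{y_{m,P}\,y_{m,P^*}}
\;\le\;1-\frac12\sum_P\pi_m(P)\,\tv\big(Y_P^{F_{Q_m}},Y_{P^*}^{F_{Q_m}}\big)^2\;.
\]
Here we used $\int\sqrt{yy'}\le\sqrt{1-\tv(y,y')^2}$. Call round $m$ \emph{bad} if $P^*$ is not typical for $F_{Q_m}$ under $\pi_m$. The right side is always at most $1$, and in a bad round it is at most $1-1/14400$. By Jensen's inequality,
\[
0\;\le\;\E\ln Z_{T+1}\;\le\;\ln N-\frac{\E[\text{number of bad rounds}]}{14400}\;.
\]
So the chosen round is bad with probability at most $14400\ln N/T\le\beta/2$. If it is not bad, Lemmas~\ref{lem:fixed} and~\ref{lem:standin} show that $\Pi(Q_m)$ is within $\beta/2+4n\delta$ of $\Pi(P^*)$. The theorem follows by convexity of total variation. \qed

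\section{Proofs}

\subsection{Proof of Corollary \ref{coro:linear}}
\label{sec:prooflinear}

The bounds increase with $n$, so we may assume that there are exactly $n\ge1$ clients. Fix one of the $2n$ views $V_i^L,V_i^R$. Let $p_x$ be its law when client $i$ holds $x$ and the other clients hold samples from $Q$. Put $p_P=\sum_xP(x)p_x$, and define $p_Q$ likewise. Averaging the privacy condition gives
\[
p_x(S)\le e^\eps p_Q(S)+\delta\qquad\text{and}\qquad p_Q(S)\le e^\eps p_x(S)+\delta
\]
for all $x$ and $S$. Let $\tilde p_x(v)$ be the point of $[e^{-\eps}p_Q(v),\,e^\eps p_Q(v)]$ nearest to $p_x(v)$. The two inequalities imply $\sum_v|p_x(v)-\tilde p_x(v)|\le2\delta$. Write
\[
\tilde p_x(v)=p_Q(v)\big(1+\beps f_v(x)\big)\;,
\]
with $f_v=0$ if $p_Q(v)=0$. Then $|f_v|\le1$, and
\[
\tv(p_P,p_Q)\;=\;\frac12\sum_v\Big|\sum_x\big(P(x)-Q(x)\big)p_x(v)\Big|
\;\le\;\frac{\beps}{2}\;\E_{v\sim p_Q}|f_v(P)-f_v(Q)|+2\delta\;.
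\]
The left side is $a_i$ or $b_i$. Let $\cD_Q$ choose one of the $2n$ views uniformly, draw $v\sim p_Q$, and return $f_v$. Summing over the views and applying Theorem~\ref{thm:hybrid} gives \eqref{eq:linear}.

Let $\Gamma_Q(x,x')=\E_{f\sim\cD_Q}f(x)f(x')$. Each term $p_Q(v)f_v(x)f_v(x')$ is continuous in $Q$ where $p_Q(v)>0$, and it tends to zero with $p_Q(v)$. So $\Gamma_Q$ is continuous in $Q$, and so is its positive semidefinite square root. Let $F_Q(x)$ be column $x$ of that square root. Then $\|F_Q(x)\|^2=\Gamma_Q(x,x)\le1$ and
\[
\|F_Q(P)-F_Q(Q)\|^2=\E_{f\sim\cD_Q}\big(f(P)-f(Q)\big)^2\;.
\]
Now \eqref{eq:vector} follows from \eqref{eq:linear} by Cauchy--Schwarz. \qed

\subsection{Proof of Theorem \ref{thm:sq}}
\label{sec:proofsq}

We search for a reference distribution by multiplicative weights, as in \cite{HR10,Fel17}. Put
\[
J=\lceil32\ln|\cX|/\eta^2\rceil+1\qquad\text{and}\qquad K=\lceil(4/\eta)\ln(2J/\beta)\rceil\;.
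\]
Start with $Q$ uniform. In each phase, draw $K$ functions independently from $\cD_Q$ and query them with tolerance $\eta/8$. If every answer is within $3\eta/8$ of the corresponding $f(Q)$, stop and output a sample from $\Pi(Q)$. Otherwise we have found $f$ and a sign $s$ with $s(f(P)-f(Q))>\eta/4$. In that case replace $Q$ by $Q'\propto Q\,e^{s\eta f/4}$ and start a new phase.

By Hoeffding's lemma, an update decreases the Kullback--Leibler divergence of $P$ from $Q$ by at least
\[
\frac\eta4\cdot\frac\eta4-\frac12\Big(\frac\eta4\Big)^2=\frac{\eta^2}{32}\;.
\]
The divergence starts at no more than $\ln|\cX|$. So there are at most $J$ phases and $JK$ queries.

Suppose that $\E_{f\sim\cD_Q}|f(P)-f(Q)|>\eta$ in some phase. Since $|f(P)-f(Q)|\le2$, each draw satisfies $|f(P)-f(Q)|>\eta/2$ with probability at least $\eta/4$, and any such draw forces an update. The algorithm stops in that phase with probability at most $(1-\eta/4)^K\le\beta/(2J)$. Hence, except with probability $\beta/2$, it stops at a $Q$ for which the expectation is at most $\eta$. For such a $Q$, \eqref{eq:linear} gives distance at most $\beta/2+4n\delta$. \qed

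\subsection{Proof of Theorem \ref{thm:threshold}}
\label{sec:proofthreshold}

Generate the inputs in two steps. Put each party in a set $I$ independently with probability $\gamma$. Then give samples from $P$ to the parties in $I$, and samples from $P_0$ to the others.

Fix $I$ with $|I|\le2t+2-k$. At least $2(k-t-1)$ parties lie outside $I$, so we can split them into groups $L$ and $R$, each of size at least $k-t-1$. For $i\in I$, the coalition $L\cup(I\setminus\{i\})$ is the complement of $R\cup\{i\}$, so it has at most $t$ members. The same is true with $L$ and $R$ exchanged. Thus $\Pi$, with clients $I$, is an $(\eps,\delta)$-private two-server protocol with at most $k$ clients.

The simulator draws $I$ itself and runs the simulator for this two-server protocol. It gives up if $|I|>2t+2-k$, which has probability $\xi$. If $t\ge(\frac12+c)k$ and $\gamma\le c$, then Chebyshev's inequality gives
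\[
\xi\;\le\;\prob\big({\rm Bin}(k,c)>2ck+2\big)\;\le\;\frac{ck}{(ck+2)^2}\;\le\;\frac18\;.\qed
\]

\subsection{Proof of Theorem \ref{thm:selection}}
\label{sec:proofselection}

Suppose that $P_1,\dots,P_N$ and $Q$ satisfy $\E_j|f(P_j)-f(Q)|\le\eta$ for all $f:\cX\to[-1,1]$, where $j$ is uniform. The distribution $\cD_Q$ does not depend on $j$. By \eqref{eq:linear}, a private two-server protocol with $n$ clients outputs $j$ under $P_j$ with average probability at most
\begin{equation}
\frac1N+n\beps\eta+4n\delta\;.
\label{eq:success}
\end{equation}
For selection, $f(P_j)-f(Q)=\alpha\,\E_Q[f\chi_j]$. Bessel's inequality gives $\eta=\alpha/\sqrt N$, as in \cite{CU21}. Then \eqref{eq:success} proves the lower bound for two servers.

Without servers, write $P_j=\alpha\,(1+\chi_j)Q+(1-\alpha)Q$, and condition on the set $I$ of Section~\ref{sec:proofthreshold}, with $\gamma=\alpha$ and $P_0=Q$. When $I$ is not too large, apply \eqref{eq:success} to the distributions $(1+\chi_j)Q$, with $|I|$ clients and $\eta=1/\sqrt N$. Averaging over $I$ gives
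\[
\frac23\;\le\;\frac18+\frac1{10}+\frac{\alpha n\beps}{\sqrt N}+\frac1{10}\;,
\]
and the lower bound follows.

For the upper bound, take one noisy sum of $F=(\chi_1,\dots,\chi_N)/\sqrt N$ over all $n$ users, and multiply it by $\sqrt N/n$. Coordinate $j$ is the empirical mean of $\chi_j$ plus a Gaussian of variance $N\sigma^2/n^2$. For the stated $n$, Hoeffding's inequality and a union bound show that all coordinates are within less than $\alpha/2$ of their means with probability $2/3$. The largest coordinate then identifies $j$. \qed

\appendix

\section{Proof of Proposition \ref{prop:line}}
\label{sec:proofline}

\noindent\textbf{Proof of (a).} Let $Q$ be uniform on the plane, and let $\theta$ be a uniformly random line. Two distinct random points of $\theta$ form a uniformly random pair of distinct points of the plane. The values of any $f$ at such a pair have nonpositive covariance. Hence $\E_\theta(f(P_\theta)-f(Q))^2\le1/q$ whenever $|f|\le1$. Apply \eqref{eq:success} with $N=q^2+q$ and $\eta=1/\sqrt q$.

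\medskip\noindent\textbf{Proof of (b).} Put $b=C_1\log(q/\delta)/(\eps\sqrt h)$ and $\lambda=\eps h/20$. Here $C_1$ is a large constant, and $C$ is large compared with $C_1$. The protocol has two steps.

\emph{Step 1.} The parties compute a noisy histogram of their points. The noise is chosen so that the share of any $hk$ parties gives $(\eps/2,\delta/4)$-privacy. Except with probability $\min\{\delta/4,\,0.01\}$, every count has error at most $b$. The parties abort if some noisy count exceeds $2b$.

\emph{Step 2.} For every line they hold five independent trials. In a trial, each party stays silent with probability $1-1/k$ if its point is on the line, and with probability $(1-1/k)(1-\lambda)$ if it is not. Otherwise it \emph{vetoes}. The parties compute a secure sum modulo $1000q^2$, to which a silent party contributes zero and a vetoing party a uniformly random element. They output a line for which some sum was zero.

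\emph{Accuracy.} Since $k\le q$, with probability $0.99$ no point is held by more than $b$ parties. If this holds and the noise is small, the parties do not abort. The true line escapes veto in each trial with probability $(1-1/k)^k\ge1/4$, and so in some trial with probability above $0.76$. Every other line misses at least $k-b$ of the parties' points. With probability $0.98$, all the sums of all these lines are nonzero. So the protocol succeeds with probability at least $0.72$.

\emph{Privacy.} Fix a coalition, an honest party $i$, and two inputs that differ at $i$. Suppose first that, in one of the two inputs, some point is held by more than $3b+1$ parties. Then under both inputs the parties abort except with probability $\delta/4$. The view is within distance $\delta/4$ of the view of Step~1 followed by an abort, so it is $(\eps,\delta)$-private.

Suppose instead that no point is held by more than $3b+1$ parties. The coalition's view of a trial can be sampled from its own inputs and coins and one bit, which says whether some honest party vetoed. Consider the $k'\ge hk-1$ honest parties other than $i$. Two lines share at most one point, so every line, with at most one exception $\theta^*$, misses at least $(k'-3b-1)/2\ge hk/4$ of their points. Outside an event of probability $5(q^2+q)e^{-\lambda hk/4}\le\delta/8$, these parties veto every trial of every line other than $\theta^*$. Those bits then carry no information about party $i$.

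In a trial of $\theta^*$, the probability of no honest veto is some $p\le e^{-h}$ if the point of $i$ is on $\theta^*$, and $p(1-\lambda)$ otherwise. The two likelihood ratios are $1/(1-\lambda)$ and $1+\lambda p/(1-p)\le1+\lambda/h$. Both are at most $e^{2\lambda/h}$, so the five trials are together $\eps/2$-private. Step~2 is therefore $(\eps/2,\delta/2)$-private. Composing it with Step~1 finishes the proof. \qed

\end{document}
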